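\documentclass[tbtags,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\fX}{\mathfrak X}
\newcommand{\TT}{\mathbb T}
\newcommand{\WW}{\mathbb W}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bu}{\mathbf u}
\newcommand{\bs}{\mathbf s}

\begin{document}

\title{Wreath Macdonald polynomials and twisted character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
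We show that the wreath Macdonald polynomials of $C_2\wr S_N$ compute the mixed Hodge polynomials of the generic $GL_n\rtimes\langle\sigma\rangle$-character varieties of a branched double cover. This proves a conjecture of Shu in every genus and rank. The proof diagonalizes the convolution of character sheaves on this disconnected group, with the fibers of Procesi bundles as eigenvalues. As consequences, we obtain the Betti numbers of these varieties, a curious Poincar\'e duality, and a positivity theorem for sums of products of wreath Macdonald polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $g\geq0$, $k\geq1$ and $n=2N+\nu\geq 1$, with $\nu\in\{0,1\}$. Gonz\'alez and Lapointe \cite{GL}, extending \cite{BLM}, introduced the multi-Macdonald polynomials and proposed to view them as Macdonald polynomials of wreath products. They factor into ordinary Macdonald polynomials. Haiman's wreath Macdonald polynomials \cite{Hai3} depend on a core, and factor similarly when the core is large, but not in general \cite{OS}. We prove here that, for $W_N=C_2\wr S_N$ and the two smallest cores, they compute the cohomology of a family of moduli spaces.

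Let $G=GL_n$, with diagonal torus $T$ and upper triangular subgroup $B$. Let $\sigma$ be the inverse transpose with respect to an antidiagonal form, alternating if $n$ is even and symmetric if $n$ is odd. Put $\bar G=G\rtimes\langle\sigma\rangle$. A semisimple class in $G\sigma$ contains an element $t\sigma$ with $t\in T$, and is determined up to $W_N$ by the point $(t_i/t_{n+1-i})_{i\leq N}$ of $T_\sigma=\Gm^N$. Set $\TT=T_\sigma^{2k}$ and $\WW=W_N^{2k}$. A point $\bu=(u_{j,i})\in\TT$ thus gives classes $C_1,\dots,C_{2k}$ and a complex variety
\begin{equation}\label{variety}
\mathcal M=\Bigl\{a_i,b_i\in G,\ c_j\in C_j\ :\ \prod_{i=1}^g a_ib_ia_i^{-1}b_i^{-1}\prod_{j=1}^{2k}c_j=1\Bigr\}/\!\!/G .
\end{equation}
It parametrizes local systems that are self-dual under the deck involution of a double cover of a genus $g$ surface with $2k$ branch points. A character of $\TT$ is \emph{admissible} if it has the form $\xi=\prod_j\prod_{i\in I_j}u_{j,i}^{\pm1}$ with $|I_1|=\dots=|I_{2k}|\geq1$. We call $\bu$ \emph{strongly generic} if $\xi(\bu)\neq\pm1$ for all admissible $\xi$.

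Let $\tilde H_\lambda$ and $\tilde H^B_\lambda$ be the modified and the wreath Macdonald polynomials, with parameters $z^2,w^2$ (see Section~\ref{SecDef}). We regard them as elements of the ring of characters of all the groups $W_m$, whose product is induction; $\tilde H_\lambda$ is induced from $S_{|\lambda|}$. Let $\nabla_\lambda$ be the coefficient of the determinant character in $\tilde H_\lambda$. Writing $a$ and $l$ for the arm and leg of a box of $\lambda$, set
\begin{align*}
D_\lambda&=\nabla_\lambda\prod\,(z^{2a+2}w^{-2l}-1)(1-z^{-2a}w^{2l+2}),\\
F_\lambda&=\nabla_\lambda\prod\, zw\,(1+z^{2a+1}w^{-2l-1})(1+z^{-2a-1}w^{2l+1}).
\end{align*}
Define $\nabla^B_\lambda$, $D^B_\lambda$ and $F^B_\lambda$ in the same way from $\tilde H^B_\lambda$, using only the boxes of even hook length. Finally, let
\[
\Omega_\nu=\sum_{2\text{-core}(\lambda)=(\nu)}\frac{F_\lambda^{\,g+k-1}}{D^B_\lambda\,(F^B_\lambda)^{k-1}}\,(\tilde H^B_\lambda)^{\otimes2k},
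\qquad
\Omega_*=\sum_\lambda\frac{F_\lambda^{\,2g+k-1}}{D_\lambda}\,\tilde H_\lambda^{\otimes 2k}.
\]

\begin{theorem}\label{main}
Suppose that $\bu$ is strongly generic and has no coordinate equal to $-1$. Let $\WW_\bu$ be its stabilizer in $\WW$, and set
\[
d=(2g-2)n^2+\sum_j\dim C_j,\qquad
\mathbb H(z,w)=\Bigl\langle\frac{\Omega_\nu\Omega_0}{\Omega_*},\ \Ind_{\WW_\bu}^{\WW}1\Bigr\rangle .
\]
Then $H^*_c(\mathcal M)$ is of Hodge--Tate type, and
\[
\sum_{i,j}\dim\mathrm{Gr}^W_{2j}H^i_c(\mathcal M)\,q^jt^i=(t\sqrt q)^{d}\ \mathbb H\bigl(t\sqrt q,\,1/\sqrt q\bigr).
\]
\end{theorem}

Up to notation and the sign of $z$, this is the conjecture of Shu \cite{Shu2}, who proved its specialization at $t=-1$. To our knowledge, even the Betti numbers of $\mathcal M$ were unknown in general.

To prove the theorem we let the eigenvalues vary. Let $\fX$ be the stack of solutions of the equation in \eqref{variety}, modulo $G$, in which each $c_j\in G\sigma$ is arbitrary and comes with a flag that it fixes. It has a natural map $\mu:\fX\to\TT$. A character $s=(s_1,\dots,s_N)$ of finite order of $\pi_1(T_\sigma)$ gives a Borel--Moore homology group $M_s$ of $\fX$ with twisted coefficients, defined in \eqref{Ms}. The stabilizer of $(s,\dots,s)$ in $\WW$ acts on it. The main work is to show that its bigraded character factors. We write $\Omega^{(m)}$ for the part of degree $m$ of a series $\Omega$, and $d_0=(2g-2)n^2+2k(n^2-N)$.

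\begin{proposition}\label{propfac}
Suppose that $s$ has $N_+$ entries $1$ and $N_-$ entries $-1$, and that its other entries fall into classes $\{c,c^{-1}\}$ of sizes $m_1,m_2,\dots$. Then
\[
[\det\otimes\Ind^{\WW}M_s]=z^{d_0+4kN}\ \Omega_\nu^{(N_+)}\,\Omega_0^{(N_-)}\,\Omega_*^{(m_1)}\Omega_*^{(m_2)}\cdots .
\]
\end{proposition}

Shu's conjecture is the wreath product counterpart of the conjecture of Hausel, Letellier and Rodriguez-Villegas \cite{HLV}. For the latter we refer to \cite{Mel1} on Poincar\'e polynomials and to \cite{SV} on the pure part; we use neither result. The idea of approaching character varieties through character sheaves is from \cite{BGN}. The link between character sheaves on $GL_n$ and Hilbert schemes is due to Ho and Li \cite{HL2}, following \cite{GNR}. It rests on a formality theorem, which we replace by a parity argument. Our idempotents are analogous to those of \cite{EH}, the stratification in Lemma~\ref{walls} is adapted from Mellit \cite{Mel2}, and $M_s$ is a Mellin transform in the sense of \cite{GaL}.

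Proposition~\ref{propfac} is proved in Section~\ref{SecProp} and Theorem~\ref{main} in Section~\ref{SecThm}. Some properties of $\mathbb H$ are derived in Section~\ref{SecCor}.

\section{Basic definitions}\label{SecDef}

\subsection{Wreath Macdonald polynomials}
Partitions are ordered by dominance. The irreducible characters $E_\lambda$ of $S_m$ are indexed by the partitions of $m$. Those of $W_N$ are indexed, through the $2$-quotient, by the partitions of $2N+\nu$ with $2$-core $(\nu)$. In both cases the one-row partition labels the trivial character. Let $\mathfrak h$ be the natural representation, of dimension $m$ or $N$. Following \cite{Hai3}, $\tilde H_\lambda$ and $\tilde H_\lambda^B$ are determined by $\langle\tilde H_\lambda,1\rangle=1$ and
\begin{equation}\label{tri}
\begin{split}
\tilde H_\lambda\otimes\textstyle\sum_i(-z^2)^i\Lambda^i\mathfrak h&\in\mathrm{span}\{E_\mu:\mu\geq\lambda\},\\
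\tilde H_\lambda\otimes\textstyle\sum_i(-w^{-2})^i\Lambda^i\mathfrak h&\in\mathrm{span}\{E_\mu:\mu\leq\lambda\}.
\end{split}
\end{equation}

Fix $s$ as in Proposition~\ref{propfac}, with its entries arranged so that equal classes have equal entries. We treat two cases together.

In \emph{case A} we pull $s$ back to $T$. Its stabilizer is $W=S_{2N_++\nu}\times S_{2N_-}\times\prod_i(S_{m_i}\times S_{m_i})$, of rank $r=n$. We let $\mathcal X$ be the corresponding product of Hilbert schemes of points of the plane. Its torus fixed points are tuples of partitions $\lambda=(\lambda^+,\lambda^-,\alpha^i,\beta^i)$, which we call \emph{cells}. The involution $\sigma$ acts on $\mathcal X$ by $-1$ on the plane and by exchanging the paired factors.

In \emph{case B} the stabilizer is $W=W_{N_+}\times W_{N_-}\times\prod_iS_{m_i}$, of rank $r=N$. A cell is \emph{principal} if $\lambda^+$ has $2$-core $(\nu)$, $\lambda^-$ has empty $2$-core, and $\alpha^i=\beta^i$ for all $i$. The principal cells index the irreducible characters of $W$. They are the torus fixed points of one connected component of the $\sigma$-fixed locus, and $\mathcal X$ now denotes this component.

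In both cases $\tilde H_\lambda,\nabla_\lambda,D_\lambda,F_\lambda$ denote products over the factors of $W$. When the two cases must be told apart, case B carries a superscript $B$. Let $K=\bar{\mathbb Q}_\ell\cong\mathbb C$, and let $A=W\ltimes K[x_1,\dots,x_r,y_1,\dots,y_r]$. It is bigraded, with $x_i$ of character $z^{-2}$ and $y_i$ of character $w^{-2}$.

\begin{theorem}[\cite{Hai1,Hai2,BF}]\label{procesi}
There is a $\Gm^2$-equivariant vector bundle $\cP$ on $\mathcal X$ with an action of $A$, such that $\cP^W=\mathcal O$ and the fiber of $\cP^*$ at $\lambda$ has character $\tilde H_\lambda$. The functor $R\Gamma(\cP\otimes-)$ is an equivalence from the equivariant derived category of $\mathcal X$ to the derived category of bigraded $A$-modules. It sends $\cP^*$ to $A$.
\end{theorem}

Near $\lambda$, the variety $\mathcal X$ has $2r$ homogeneous coordinates. They come in pairs $\phi^+,\phi^-$, of characters $z^{-2a-2}w^{2l}$ and $z^{2a}w^{-2l-2}$, one pair for each box occurring in $D_\lambda$. The Lagrangian $Z=\{y=0\}$ is the disjoint union of affine spaces $L_\lambda$. Each is locally defined by the $\phi^-$, and $\bar L_\lambda\subset\bigcup_{\mu\geq\lambda}L_\mu$ \cite[Ch.~7]{Nak}. By Sumihiro's theorem, $L_\lambda$ is closed in an invariant affine open set, on which we may assume $\cP$ to be equivariantly trivial.

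\subsection{Convolution}
We work over a finite field of large characteristic, with the graded $\ell$-adic sheaves of \cite{HL1}. These are mixed complexes in which the Frobenius weight is made into a grading. They have the six operations and a perverse $t$-structure. We use the ind-completion of the bounded constructible ones, and write $\omega$ for dualizing complexes.

The spaces $\Hom^*(X,Y)$ are graded by degree $i$ and weight $m$. The character of such a space is $[V]=\sum\dim V^i_m\,z^{-i}w^{m-i}$, and rational functions are expanded in increasing weights. A monomial in $z,w$ also denotes the corresponding shift, so that $X[-1]=(zw)^{-1}X$. All subcategories are closed under shifts, and $\Loc(X)$ is the localizing subcategory generated by $X$. If $\phi$ is a homogeneous endomorphism of $X$, its cone is written $X/\!\!/\phi$.

Let $\mathsf m$ be $!$-pullback followed by $*$-pushforward along
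\[
\bar G/G\times\bar G/G\longleftarrow(\bar G\times\bar G)/G\longrightarrow\bar G/G,
\]
where the second map is multiplication. Convolution is $X\star Y=\mathsf m(X\boxtimes Y)$. Its unit is $\delta=i_*\omega$, where $i:\{1\}/G\to G/G$. Put $\tau(X)=\Hom^*(i_*K,X)$. For constructible $Y$, let $Y^\vee$ be the Verdier dual of its pullback by inversion. The left adjoint of $Y\star-$ is a shift of the $!$-convolution with $Y^\vee$, and $\tau(Y\star X)=\Hom^*(Y^\vee,X)$.

Sheaves on $G$ commute with all sheaves. The map $(a,b)\mapsto(aba^{-1},a)$ and its square give natural isomorphisms
\begin{equation}\label{braid}
\mathsf m(\mathrm{sw}^*X')\cong\mathsf m(X'),\qquad \sigma^*X\star Y\cong X\star Y .
\end{equation}
Here $X'$ lives on $G\times G$, $\mathrm{sw}$ exchanges the two factors, $X$ lives on $G$, and $Y$ lives on $G\sigma$. They are the identity for $X'=\delta\boxtimes\delta$ and for $X=\delta$.

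Let $\mathcal D$ be the direct image of $\omega$ under the map $G/G\to G/G\times G/G$, $a\mapsto(a,a^{-1})$. Then $\mathcal F=\mathsf m(\mathcal D)$ is the direct image of $\omega$ under the commutator map. Convolving on $G\times G$, we have by base change
\begin{equation}\label{kernel}
\mathsf m(\mathcal D\star(X\boxtimes Y))=\mathcal F\star X\star Y,\qquad
\tau(\mathcal D\star(X\boxtimes Y))=\tau(X\star Y).
\end{equation}

\subsection{Character sheaves}
Let $\pi$ be the map $B/B\to G/G$ in case A, and the map $B\sigma/B\to G\sigma/G$ in case B. Its source has dimension $0$ and maps to the torus $T$ or $T_\sigma$. Let $\cL_s$ be the Kummer sheaf of $s$ on this torus. We let $W$ act trivially on its fiber at $1$. Let $y_1,\dots,y_r$ be the logarithms of the monodromies, and let $\check\cL_s$ be the tensor product of $\cL_s$ with the ind-unipotent local system of fiber $K[y]^*$. Put
\[
\cS=\pi_*\cL_s,\qquad\check\cS=\pi_*\check\cL_s .
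\]
The map $\pi$ is small, so $W$ acts on both. We denote their isotypic components by $\chi_\lambda$ and $\check\chi_\lambda$, or by $\chi_E$ and $\check\chi_E$. Using the sheaf $\check\cS$ of case B, we define
\begin{equation}\label{Ms}
M_s=\tau\bigl(\mathcal F^{\star g}\star\check\cS^{\star2k}\bigr)=H^*\bigl(\fX,\ \omega\otimes\mu^*\check\cL_s^{\,\boxtimes2k}\bigr).
\end{equation}

\begin{theorem}[\cite{Lus1,Lus2,Wal,Shu1}]\label{lusztig}
Each simple character sheaf on $\bar G$ with central character $s$ belongs to a cell.
\begin{enumerate}
\item If $I$ is an upper set of cells, the triangulated category $\mathcal I$ generated by the sheaves with cell in $I$ is stable under $*$- and $!$-convolution with any constructible complex.
\item The sheaf $\chi_\lambda$ belongs to the cell $\lambda$. On $G$ there are no other such sheaves, and on $G\sigma$ the others are orthogonal to $\cS$. Sheaves with non-conjugate central characters are orthogonal.
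\end{enumerate}
\end{theorem}

The cells are Lusztig's two-sided cells \cite[III]{Lus1}, \cite[IX]{Lus2}. Part (1) holds because convolution commutes with the functor from the Hecke category to sheaves on $\bar G/G$. Since that functor preserves purity, the cell of a sheaf can be read off its characteristic function. For $\chi_\lambda$ in case B, this function is proportional to the extension to $G\sigma$ of the irreducible character of $GL_n(\mathbb F_q)$ with parameters $(s,\lambda)$ \cite{Wal,Shu1}.

\section{Proof of Proposition~\ref{propfac}}\label{SecProp}

\subsection{From sheaves to modules}
In either case, let $\mathcal C=\Loc(\cS)$ and $\Psi(X)=\tau(\check\cS\star X)$.

\begin{lemma}\label{block}
There is a dg algebra $\mathbf A$ with cohomology $A$, and a fully faithful continuous functor from $\mathcal C$ to dg $\mathbf A$-modules whose cohomology is $\Psi$. We have
\[
\Psi(\chi_E)=E\otimes K[x],\qquad\Psi(\check\chi_E)=E\otimes K[x]\otimes K[y]^* .
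\]
In case A we also have $\Psi(\delta)\cong z^{-n^2-n}\,\Psi(\check\chi_{\det})$.
\end{lemma}

\begin{proof}
Stratify the pairs of flags fixed by a common element according to their relative position $v$. It lies in $S_n$ in case A and in $W_N$ in case B. Up to unipotent groups, each stratum is $T/T$, respectively $T\sigma/T$. So $\Hom^*(\pi_*\cL,\pi_*\cL')$ has a spectral sequence with one term for each $v$. This term is the cohomology of the torus with coefficients in $\mathcal Hom(\cL,v\cL')$, tensored with the ring $K[x]$ of Chern classes.

Consider the pro-object $\hat\cS=\check\cS^\vee$, so that $\Psi=\Hom^*(\hat\cS,-)$, and let $\mathbf A=R\End(\hat\cS)^{\rm op}$. The terms for $\End^*(\hat\cS)$ are $K[x,y]$ if $v\in W$, and $0$ otherwise. They are even, and they inject into the corresponding terms over the regular semisimple locus. There the relations of $A$ are evident. Hence $H^*\mathbf A=A$, and the same argument computes $\Psi(\cS)$ and $\Psi(\check\cS)$. By the Koszul resolution, $\cS$ lies in the thick subcategory generated by $\hat\cS$. This gives full faithfulness.

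Finally, $\Psi(\delta)=H^*(\mathrm{pt}/B,\omega)\otimes K[y]^*$, and $2\dim B=n^2+n$. The lowest class is the fundamental class of the flag variety, on which $W$ acts by the sign.
\end{proof}

As $A$ has finite global dimension, there is a convergent spectral sequence
\begin{equation}\label{uct}
\Ext_A(\Psi X,\Psi Y)\Longrightarrow\Hom^*(X,Y)\qquad(X,Y\in\mathcal C).
\end{equation}
Moreover, $X\in\mathcal C$ is constructible exactly when $\Psi X$ is finitely generated. Since $H^r_{(y)}(K[y])=w^{2r}\det\otimes K[y]^*$, Theorem~\ref{procesi} gives
\begin{equation}\label{Scheck}
\Psi(\det\otimes\check\cS)=w^{-2r}H^r_Z(\cP\otimes\cP^*),
\end{equation}
where $A$ acts through $\cP$, and the action of $W$ on $\det\otimes\check\cS$ is the one on $\cP^*$.

\begin{lemma}\label{support}
For an upper set $I$, the modules $E_\lambda\otimes K[x]$ with $\lambda\in I$ generate the category of complexes on $\mathcal X$ supported on $Z_I=\bigcup_{\lambda\in I}L_\lambda$.
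\end{lemma}

\begin{proof}
The sequence $y$ cuts out a subset of codimension $r$, so it is regular on $\cP^*$. Thus $E_\lambda\otimes K[x]$ corresponds to the Cohen--Macaulay sheaf $\mathcal E_\lambda=(E_\lambda\otimes\cP^*/y\cP^*)^W$. Its support is a union of components $\bar L_\mu$. Its derived fiber at $\mu$ has character $\langle\tilde H_\mu\otimes\sum(-w^{-2})^i\Lambda^i\mathfrak h,E_\lambda\rangle$. By \eqref{tri} this vanishes unless $\mu\geq\lambda$. It is nonzero for $\mu=\lambda$, because the $\tilde H_\mu$ form a basis.

Let $\mu$ be minimal among the components of the support. The point $\mu$ lies on no other component, so the character there is nonzero and $\mu\geq\lambda$. Hence all components satisfy $\mu\geq\lambda$. The point $\lambda$ lies on one of them, which can only be $\bar L_\lambda$.

Now let a complex supported on $Z_I$ be right orthogonal to the $\mathcal E_\lambda$, $\lambda\in I$. Take $\lambda$ minimal in $I$. By induction the complex has no local cohomology along $Z_{I\setminus\lambda}$, so it is a direct image from an affine neighborhood of $L_\lambda$. On an affine scheme, a perfect complex generates all complexes supported on its support \cite{Nee}. So the complex is zero.
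\end{proof}

\subsection{The idempotents}
Let $\Gamma_IX\to X$ be the colocalization onto $\Loc(\mathcal I)$. By Theorem~\ref{lusztig}(1) and adjunction, both $\Loc(\mathcal I)$ and its right orthogonal are ideals. Hence $\Gamma_IX=X\star\Gamma_I\delta$. Define
\[
e_\lambda=\mathrm{cone}\,(\Gamma_{>\lambda}\delta\to\Gamma_{\geq\lambda}\delta),\qquad f_\lambda=\check\chi_{\det}\star e_\lambda .
\]
The object $e_\lambda$ is idempotent. Let $S_\lambda$ be the span of the homogeneous elements of $K[\phi^+][[\phi^-]]$, the completion of $\mathcal O_{\mathcal X}$ along $L_\lambda$. It is a regular graded-local ring.

\begin{lemma}\label{cells}
In either case, $\check\cS$ has a finite filtration with layers $\check\cS\star e_\lambda$, where $\lambda$ runs over the torus fixed points of $\mathcal X$. This filtration splits after applying $\Psi$, as a filtration of vector spaces. Moreover:
\begin{enumerate}
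\item $\det\otimes\check\cS\star e_\lambda\cong\tilde H_\lambda\otimes f_\lambda$;
\item $\End^*(f_\lambda)=S_\lambda$;
\item $\tau(f_\lambda\star f_\lambda)\cong w^{-2r}\nabla_\lambda^{-1}H^r_{(\phi^-)}(S_\lambda)$, which has character $z^{2r}/D_\lambda$;
\item in case A, $e_\lambda\cong z^{-n^2-n}f_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi=\bigoplus_{\lambda\in I}\chi_\lambda$ and $\mathbf E=R\End(\chi)$. By Theorem~\ref{lusztig}(2),
\[
\Gamma_I\check\cS=\chi\otimes_{\mathbf E}R\Hom(\chi,\check\cS).
\]
Filter $\mathbf A$ and its modules by their cohomological truncations. The filtered module $\chi$ has a finite projective resolution, so $\mathbf E$ and $R\Hom(\chi,\check\cS)$ inherit filtrations. Their associated graded objects are the same constructions performed over $A$. All three factors have finite dimensional cohomology in each weight, and no negative weights. The weight $0$ part of $\mathbf E$ is semisimple. So the filtration of the tensor product is finite in each weight.

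By Lemma~\ref{support} and \eqref{Scheck}, we get a convergent spectral sequence of $A$-modules from $w^{-2r}R\Gamma_{Z_I}(\cP\otimes\cP^*)[r]$ to $\Psi(\det\otimes\Gamma_I\check\cS)$. Local cohomology along each $L_\lambda$ is concentrated in degree $r$, hence so is local cohomology along $Z_I$. The spectral sequence therefore collapses, naturally in $I$. It follows that the maps $\Psi(\Gamma_I\check\cS)\to\Psi(\check\cS)$ are injective, and that
\[
\Psi(\det\otimes\check\cS\star e_\lambda)=w^{-2r}H^r_{L_\lambda}(\cP\otimes\cP^*).
\]
It also follows that, if $\lambda$ is minimal in $I$, the natural map from $\check\cS\star e_\lambda$ to the cone of $\Gamma_{I\setminus\lambda}\check\cS\to\Gamma_I\check\cS$ is an isomorphism. This gives the filtration.

In particular $\Psi f_\lambda=w^{-2r}H^r_{L_\lambda}(\cP)$. Its self-extensions are the cohomology of $\mathcal O$ on the affine formal neighborhood of $L_\lambda$, which is $S_\lambda$ in degree $0$. Since $\cP^*$ is trivial near $L_\lambda$, \eqref{uct} gives (1) and (2). Taking the $\det$-component of $\Psi f_\lambda$ gives (3).

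In case A, the module $\Psi(\check\chi_{\det})$ has no higher self-extensions. So Lemma~\ref{block} and \eqref{uct} identify the colocalization of $\delta$ onto $\mathcal C$ with $z^{-n^2-n}\check\chi_{\det}$. This gives (4).
\end{proof}

From now on $\lambda$ is a principal cell and $e=e_\lambda$. We write $S=\End^*(e)$ for the ring of case A, with maximal ideal $\mathfrak m$. We write $f$ and $S^B$ for the objects of case B. The ring $S$ acts on every object $X\star e$. By (1) and (4), the objects $X\star e$ with $X$ on $G$ form the category $\Loc(e)$, and $\tau$ is conservative on it.

Let $e^0\to e$ be the $\mathfrak m$-local cohomology of $e$ \cite{BIK}. It is idempotent, and $\Loc(e^0)$ is generated by the Koszul object $\kappa=e/\!\!/(\phi^\pm)$. By (3) and (4), $\tau(e^0)$ is a shift of the injective hull $H^{2n}_{\mathfrak m}(S)$ of the residue field. Its socle has character
\begin{equation}\label{socle}
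\varsigma=z^{-2n^2}(zw)^{-n}\nabla_\lambda^{-1}.
\end{equation}
We claim that
\begin{equation}\label{inj}
\Hom^*(X,e^0)=\Hom_S(\tau X,\tau e^0)\qquad(X\in\Loc(e^0)).
\end{equation}
Both sides are cohomological and send sums to products. For $X=\kappa$ both are one dimensional, and the canonical map from a shift of $\kappa$ to $e^0$ induces the inclusion of the socle. The claim follows.

The objects $e$ and $e^0$ are obtained from $\delta$ by colocalizations and localizations, which are universal. So the isomorphisms \eqref{braid} remain the identity when $\delta$ is replaced by $e$ or $e^0$. For the same reason, an automorphism of $X$ induces a unique compatible automorphism of $X\star e^0$. Everything in case A also applies to $G\times G$. There the idempotents are external products, by the K\"unneth formula.

\subsection{Branch points}
The automorphism $\sigma$ fixes $e$ and acts on $S$. It acts on the birational subring $K[x,y]^W$ as the involution of $\mathcal X$, hence it does so on $S$. Choose the coordinates to be eigenvectors, and let $J$ be the ideal generated by the anti-invariant ones.

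\begin{lemma}\label{branch}
The action of $S$ on $f$ induces an isomorphism $S/J\cong S^B$.
\end{lemma}

\begin{proof}
By \eqref{braid}, an element of $S$ and its image under $\sigma$ act equally on $f$. So $J$ acts by zero.

We next show that $\mathfrak mS^B$ has finite colength. The module $\Psi(\kappa)$ is finite dimensional. So $\kappa$ is constructible, and $H^{>0}(\mathrm{pt}/G)$ acts nilpotently on it. The horocycle transform of a character sheaf on $G$ is $T$-monodromic. The pullback of $\check\cL_s\otimes\cL_s^{-1}$ along the surjection $T\to T_\sigma$ has finite dimensional cohomology. Hence the convolution of $\kappa$ with the sheaf $\check\cS$ of case B is constructible, and so is its summand $\kappa\star f$.

Thus $\Psi(\kappa\star f)$ is finitely generated over $K[x]$. It is killed by a power of $H^{>0}(\mathrm{pt}/G)$, so it is finite dimensional. By \eqref{uct}, so is $\End^*(\kappa\star f)$. The maximal ideal of $S^B$ therefore acts nilpotently on the Koszul object $\kappa\star f=f/\!\!/(\phi^\pm)$. This means that $\mathfrak mS^B$ has finite colength.

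The $2N$ invariant coordinates thus form a regular sequence in $S^B$. They have the same characters as the coordinates of $S^B$, since both span the cotangent space of the $\sigma$-fixed locus. Computing the Euler characteristic of $\mathrm{Tor}^{S^B}(S^B/\mathfrak mS^B,K)$ with the two Koszul complexes, we get $[S^B/\mathfrak mS^B]=1$. So they are coordinates of $S^B$.
\end{proof}

\subsection{Eigenvalues and parity}
The next lemma treats handles and pairs of branch points at once. Let $\theta$ be either $\sigma$ acting on $G$, or $\mathrm{sw}$ acting on $G\times G$. In the second case, $e^0$ and $S$ stand for the objects attached to the cell $(\lambda,\lambda)$. Let $\psi_1,\dots,\psi_m$ be the $\theta$-anti-invariant coordinates. Let $\Lambda^j$ be the $j$th exterior power of a space with character $\sum_i(zw\psi_i)^{-1}$. Let $\epsilon$ be the scalar by which $\theta$ acts on the socle of $\tau(e^0)$.

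\begin{lemma}\label{tower}
Let $X\in\Loc(e^0)$ carry an isomorphism $\theta^*X\cong X$ that acts trivially on $\tau X$. Suppose that $\tau X\cong V\otimes\tau(e^0)^{\psi=0}$, with $V$ finite dimensional. Then $X$ has a finite filtration with layers $V\otimes\Lambda^j\otimes e^0$. The isomorphism extends to this filtration, and acts on the $j$th layer by $\epsilon(-1)^j$. Moreover, $\epsilon$ does not depend on the principal cell $\lambda$.
\end{lemma}

\begin{proof}
The Koszul complex of the $\psi_i$ on $V\otimes\tau(e^0)$ is an injective resolution of $\tau X$. It is $\theta$-equivariant if $\theta$ acts on $V\otimes\Lambda^j$ by $\epsilon(-1)^j$. By \eqref{inj}, the first map of the resolution is realized by a unique map $X\to V\otimes e^0$, which is therefore equivariant. The isomorphism extends to the cone, whose $\tau$ is the cokernel. Repeat the argument. After $m+1$ steps we reach an object with $\tau=0$, which is zero.

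For $\mathrm{sw}$, the scalar is the Koszul sign $(-1)^n$, by \eqref{socle}. As for $\sigma$, it acts on $\Psi(\delta)$ through its natural action on $K[x]\otimes K[y]^*$, up to one global sign. So it acts on the socle of $\tau(e^0)$ as on the fiber at $\lambda$ of the linearized line bundle $\cP^{\det}\otimes\det T\mathcal X$, up to that sign. This scalar is constant on a connected component of the fixed locus.
\end{proof}

We apply the lemma twice. Note that
\begin{equation}\label{Fformula}
F_\lambda=\nabla_\lambda(zw)^r\prod_\phi\bigl(1+(zw\phi)^{-1}\bigr)
\end{equation}
in both cases, the product being over all $2r$ coordinates.

\emph{Handles.} Take $X=\mathcal D\star(e^0\boxtimes e^0)$. By \eqref{kernel}, $\tau X=\tau(e^0\star e^0)=\tau(e^0)$. The two copies of $S$ act on it in the same way. The exchange acts trivially, because it does so on $\tau(e^0\star\delta)$. So the lemma applies, with $[V]=\varsigma^{-1}$. We apply $\mathsf m$ and use \eqref{braid}. We find that $\mathcal F\star e^0$ is filtered by shifts of $e^0$, with total multiplicity
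\begin{equation}\label{handle}
z^{2n^2}F_\lambda .
\end{equation}
The automorphism of $\mathcal F$ induced by the exchange acts on the $j$th layer by $\epsilon(-1)^j$.

\emph{Pairs of branch points.} Let $\check\chi,\check\chi'$ be two isotypic components of $\det\otimes\check\cS$ in case B. Let $h,h'$ be the corresponding coefficients of $\tilde H^B_\lambda$. Put $\mathcal Q=\check\chi\star\check\chi'$ and take $X=\mathcal Q\star e^0$.

The automorphism $\sigma$ preserves $B\sigma$ and acts trivially on $T_\sigma$. This gives $\sigma^*\check\cS\cong\check\cS$, and hence $\sigma^*\mathcal Q\cong\mathcal Q$. It acts trivially on $\Psi(\check\cS)$, because it fixes $x$, $y$ and $W$ in case B. So it acts trivially on the subquotient $\tau(\mathcal Q\star e)$, and on its local cohomology $\tau X$. By Lemmas~\ref{cells} and~\ref{branch}, $\tau X$ has the required form, and its socle has character $hh'z^{2N}(zw)^{-N}/\nabla^B_\lambda$. By \eqref{socle} and \eqref{Fformula}, $\mathcal Q\star e^0$ is filtered by shifts of $e^0$, with total multiplicity
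\begin{equation}\label{pair}
hh'\,z^{2n^2+2N}F_\lambda/F^B_\lambda .
\end{equation}
By \eqref{braid}, the functor $Y\mapsto\mathcal Q\star Y$ on sheaves on $G\sigma$ has a natural automorphism. When $Y=Y\star e^0$, it acts on the $j$th layer by $\epsilon(-1)^j$.

In both applications, the shifts in the $j$th layer have degree congruent to $j$ modulo $2$, up to a constant independent of $\lambda$.

\begin{proof}[Proof of Proposition~\ref{propfac}]
Choose isotypic components $\check\chi_1,\dots,\check\chi_{2k}$ of $\det\otimes\check\cS$, with coefficients $h_1,\dots,h_{2k}$ in $\tilde H^B_\lambda$. Group $\check\chi_2,\dots,\check\chi_{2k-1}$ into pairs $\mathcal Q_1,\dots,\mathcal Q_{k-1}$. For $Y$ on $G\sigma$, set
\[
\Phi(Y)=\tau(\check\chi_1\star\mathcal F^{\star g}\star\mathcal Q_1\star\dots\star\mathcal Q_{k-1}\star Y).
\]
Then $\Phi(\check\chi_{2k})$ is the corresponding isotypic component of $\det\otimes M_s$. The automorphisms above combine into a natural automorphism $\Pi$ of $\Phi$.

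Call $Y$ \emph{good} if $\Phi(Y)$ is finite dimensional in each weight, and the only eigenvalue of $\Pi$ in degree $i$ is $\epsilon_0(-1)^i$. Here $\epsilon_0$ is the product of the constants met above. It does not depend on $\lambda$. Connecting maps between good objects vanish, since they commute with $\Pi$ and have odd degree.

Let $\bar f=f/\!\!/(\phi^+)$, using the $N$ coordinates $\phi^+$ of $S^B$. Then $\bar f=\bar f\star e^0$. The space $\tau(\check\chi_1\star\bar f)$ is even, with character $h_1z^{2N}\prod(1-\phi^+)/D^B_\lambda$. The filtrations of the $g$ handles and the $k-1$ pairs give a finite spectral sequence converging to $\Phi(\bar f)$. On its first page $\Pi$ acts by $\epsilon_0(-1)^i$ in degree $i$. So it degenerates and $\bar f$ is good. The character $[\Phi(\bar f)]$ is the product of the one just found with the factors \eqref{handle} and \eqref{pair}.

The weights of $\Phi(f)$ are bounded below. Indeed, $f$ and the $\check\chi_j$ are built by colimits from shifts of $\cS$ of weight bounded below. And $\tau(\mathcal F^{\star g}\star\cS^{\star2k})$ is the Borel--Moore homology of a stack of finite type.

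Now suppose that $\Phi(Y)$ has weights bounded below, that $\phi$ is an endomorphism of $Y$ of positive weight and even degree, and that $Y/\!\!/\phi$ is good. The space $\Phi(Y)/\phi$ embeds in $\Phi(Y/\!\!/\phi)$, so $Y$ is good by induction on the weight. Then $\phi$ is injective on $\Phi(Y)$ by parity. Applying this $N$ times, we see that $f$ is good and that $[\Phi(f)]=[\Phi(\bar f)]/\prod(1-\phi^+)$.

By Lemma~\ref{cells}, $\check\chi_{2k}$ has a finite filtration with layers $h_{2k}f_\lambda$. They are all good, so their characters add up:
\[
[\det\otimes M_s]=z^{2n^2(g+k-1)+2kN}\sum_{\lambda\ \mathrm{principal}}\frac{F_\lambda^{\,g+k-1}}{D^B_\lambda(F^B_\lambda)^{k-1}}\,(\tilde H^B_\lambda)^{\otimes2k}.
\]
The exponent of $z$ is $d_0+4kN$. The sum factors over $\lambda^+$, $\lambda^-$ and the $\alpha^i$. Each $\alpha^i$ contributes $F_{\alpha^i}^2$ to $F_\lambda$, and $F_{\alpha^i}$, $D_{\alpha^i}$ to $F^B_\lambda$, $D^B_\lambda$. So it gives the corresponding term of $\Omega_*$.
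\end{proof}

\section{Proof of Theorem~\ref{main}}\label{SecThm}

Let $\cK=\mu_*\omega$, a bounded below complex on $\TT$ with constructible cohomology. It is $\WW$-equivariant, because the map from $B\sigma/B$ to its image in $G\sigma/G\times T_\sigma$ is small. Over the regular locus, $\WW$ acts by permuting the flags. The Chern classes $x_{j,i}$ of the flags act on $\cK$.

For a character $\bs=(s^1,\dots,s^{2k})$ of $\pi_1(\TT)$, put $M_\bs(-)=H^*(\TT,-\otimes\check\cL_\bs)$. For $\bs=(s,\dots,s)$ we have $M_\bs(\cK)=M_s$. By Theorem~\ref{lusztig}, $M_\bs(\cK)=0$ unless all the $s^j$ are $W_N$-conjugate.

A \emph{wall} $P$ is a set, possibly empty, of admissible characters in disjoint sets of variables, each taken up to inversion. Their common kernel is a subtorus $\TT_P$. It meets the regular locus, because $2k\geq2$. Their span is a subspace $\Delta_P$ of $X^*(\TT)\otimes K$, which determines $P$.

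\subsection{Composition factors}
We identify characters and cocharacters of $T$. Suppose that $\eta\in\{0,\pm1\}^n$ is fixed by a conjugate $\sigma'$ of $\sigma$. Then $\eta$ extends to a character of its centralizer in $\bar G$ that is trivial on $\sigma'$. On the outer coset, this extension is $c\mapsto\det(c^2|V_1)$, where $V_1$ is the weight $1$ space of $\eta$. We use this as follows:

\smallskip
$(*)$ If a solution of the equation in \eqref{variety} centralizes $\eta\neq0$, then its eigenvalues satisfy $\xi=1$, where $\xi$ is the admissible character determined by $V_1$.
\smallskip

\noindent For a general cocharacter, the same holds for each positive weight space.

\begin{lemma}\label{walls}
The perverse composition factors of $\cK$ are shifts of sheaves $\cL\otimes\omega_{\TT_P}$, where $P$ is a wall and $\cL$ is a Kummer sheaf on $\TT_P$.
\end{lemma}

\begin{proof}
Write the $j$th flag as $g_jB$, with $g_1=1$. Then $\fX$ is the quotient by $B$ of a variety, which we stratify by the Bruhat cells of the $a_i$, $b_i$ and $g_j$. Let $v_j\in S_n$ be the cell of $g_j$. The quotient by $B$ and affine bundles only contribute shifts, so we ignore them.

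Let $U$ be the unipotent radical of $B$. On a stratum, each factor of the equation can be conjugated by $U$, and $c_1$ absorbs any element of $U$. So we may insert free elements of $U$ between the factors and at both ends. Write $c_j=U_1\dot v_jU_2t_j\sigma\dot v_j^{-1}U_1^{-1}$. Write $a_i=U_1\dot aU_2$ and $b_i=U_3\dot bU_4$, with $\dot a,\dot b$ monomial. The commutator is
\[
U_1\,\dot a\,(U_2U_3)\,\dot b\,(U_4U_2^{-1})\,\dot a^{-1}(U_1^{-1}U_4^{-1})\,\dot b^{-1}U_3^{-1},
\]
and its three inner unipotent factors vary independently. The equation therefore becomes a word in monomial matrices separated by free elements of $U$.

Factor the monomial matrices into simple reflections $\dot s$, and multiply from left to right. At each step, $UmU\dot sU$ is either $Um\dot sU$, or its union with the sets $Um\dot s\rho(c)U$. Here $\rho(c)$, $c\in\Gm$, runs over the antidiagonal elements of the root subgroup $SL_2$. This cuts the stratum into affine bundles over varieties
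\[
Y=\Bigl\{\prod_i\dot a_i\dot b_i\dot a_i^{-1}\dot b_i^{-1}\prod_j\dot v_jt_j\sigma\dot v_j^{-1}\prod_l\rho_l(c_l)=1\Bigr\},
\]
where the factors $\rho_l$ have been moved to the end by conjugation.

If it is not empty, $Y$ is a coset of a diagonalizable group, and $Y\to\TT$ is a translate of a homomorphism. So the factors of the direct image of $\omega_Y$ are Kummer sheaves on the components of the image.

Let $\Gamma\subset S_n\rtimes\langle\sigma\rangle$ be generated by the images of the $\dot a_i$, $\dot b_i$, $\dot v_j\sigma\dot v_j^{-1}$ and $\rho_l$. A character of $\TT$ is locally constant on $Y$ if and only if its differential is obtained by applying some $\eta\in\mathbb Q^n$ to the differential of the equation. We examine the factors from left to right. For a commutator with permutations $\alpha,\beta$, the condition is that $\eta$ be fixed by $\alpha\beta\alpha^{-1}$ and by $\alpha\beta\alpha^{-1}\beta^{-1}\alpha^{-1}$, which generate $\langle\alpha,\beta\rangle$. For the other factors, it is that $\eta$ be fixed by their image. So these characters span the space
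\begin{equation}\label{Delta}
\{(v_1^{-1}\eta,\dots,v_{2k}^{-1}\eta):\eta\text{ is fixed by }\Gamma\}.
\end{equation}
As $\Gamma$ acts by signed permutations, its invariants have a basis of vectors in $\{0,\pm1\}^n$ with disjoint supports. Hence \eqref{Delta} is $\Delta_P$ for a wall $P$. By $(*)$ the image of $Y$ lies in $\TT_P$. It has the same dimension, so it equals $\TT_P$.
\end{proof}

Let $\mathcal N=\bigoplus_j{}^pH^j(\cK)$. Its \emph{$P$-part} is its image in the Serre quotient by the factors with support other than $\TT_P$. A linear form $\zeta$ on $X^*(\TT)\otimes K$ gives a linear form $\zeta(x)$ in the Chern classes, and a linear form $\zeta(y)$ in the logarithms of monodromy.

\begin{lemma}\label{xaction}
On the $P$-part of $\mathcal N$, the operator $\zeta(x)$ is nilpotent if $\zeta$ vanishes on $\Delta_P$, and injective otherwise.
\end{lemma}

\begin{proof}
We may work over the regular locus, where $\WW$ acts geometrically. After applying an element of $\WW$, we can assume that $(\eta,\dots,\eta)$ is a general vector of $\Delta_P$, with $\eta$ dominant and $\sigma$-invariant. Let $Q\supset L$ be the parabolic and Levi subgroups defined by $\eta$. Let $\fX_Q\subset\fX$ be the closed substack on which all $a_i,b_i,g_j$ lie in $Q$. It is a union of strata.

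Suppose that a stratum contributes a factor with support $\TT_P$. By \eqref{Delta} and $v_1=1$, the vector $\eta$ is fixed by $\Gamma$ and by all the $v_j$. So the stratum lies in $\fX_Q$. Hence $\fX_Q$ and $\fX$ give the same $P$-part.

Let $\fX_L$ be the analogue of $\fX$ for $L$. The fundamental group of the punctured surface is free. So $\fX_Q\to\fX_L$ is an affine bundle modulo a unipotent group, and $\fX_L$ gives the same $P$-part up to a shift. By $(*)$, $\fX_L$ maps into $\TT_P$. The $P$-part is therefore computed by $H^*(\fX_{L,t},\omega)$, for $t$ general in $\TT_P$.

An automorphism of a point of this fiber commutes with the regular element $c_1$, so it lies in a torus. By $(*)$, the identity component of the automorphism group is the central torus $Z_P$ with Lie algebra $\Delta_P$. Thus $H^*(\fX_{L,t},\omega)$ is the tensor product of $H^*(\mathrm{pt}/Z_P)$ with a finite dimensional space. On it, $\zeta(x)$ acts as $\zeta|_{\Delta_P}$ plus a commuting nilpotent operator.
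\end{proof}

\begin{lemma}\label{additive}
The equivariant character of $M_\bs(\cK)$ is the sum of the characters of $M_\bs$ on the perverse composition factors of $\cK$.
\end{lemma}

\begin{proof}
The space $M_\bs(\cL\otimes\omega_{\TT_P})$ is zero unless $\cL\otimes\cL_\bs$ is trivial on $\TT_P$. In that case it is
\begin{equation}\label{mellin}
z^{2\dim\TT_P}\,\mathrm{Sym}(w^2\Delta_P).
\end{equation}
It is concentrated in one degree. The operator $\zeta(y)$ is zero on it if $\zeta$ vanishes on $\Delta_P$, and surjective otherwise.

By Lemma~\ref{xaction}, the kernels of high powers of suitable $\zeta(x)$ give a finite $K[x]$-stable filtration of $\mathcal N$. Each subquotient $\mathcal N_P$ has factors with a single support $\TT_P$. The functor $M_\bs$ is exact on such sheaves. So on $M_\bs(\mathcal N_P)$, a form vanishing on $\Delta_P$ gives operators $\zeta(x)$ and $\zeta(y)$ that are nilpotent in each degree. Any other form gives an injective $\zeta(x)$ and a surjective $\zeta(y)$.

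It follows that every homogeneous $K[x,y]$-linear map $M_\bs(\mathcal N_P)\to M_\bs(\mathcal N_{P'})$ with $P\neq P'$ is zero. If $\Delta_{P'}\not\subset\Delta_P$, use a form $\zeta(x)$ vanishing on $\Delta_P$ but not on $\Delta_{P'}$. Otherwise, use a form $\zeta(y)$ vanishing on $\Delta_{P'}$ but not on $\Delta_P$.

So the connecting maps of the filtration of $\mathcal N$ vanish. The differentials of the perverse spectral sequence also vanish, because they relate walls of different dimensions. Thus nothing cancels, and the equality of dimensions implies the equivariant statement.
\end{proof}

\subsection{Integration over the characters}

\begin{proof}[Proof of Theorem~\ref{main}]
Spread out, and reduce modulo a general prime of large characteristic. This preserves the hypotheses on $\bu$ and the weight filtration. Let $v\in\WW_\bu$, and let $\hat\TT$ be the complex torus of characters of $\pi_1(\TT)$. Both Proposition~\ref{propfac} and Lemma~\ref{additive} express the function
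\[
\bs\longmapsto\tr\bigl(v\,|\,M_\bs(\cK)\bigr)
\]
on the torsion points of $\hat\TT^v$ as a combination of indicator functions of cosets of subtori. We compute its integral with respect to the Euler characteristic in two ways.

First use Lemma~\ref{additive}. Only the factors $\cL\otimes\omega_{\TT_P}$ fixed by $v$ contribute. If $P$ is not empty, then $v$ permutes its characters up to inversion. No power of $v$ inverts one of them, say $\xi$, since this would give $\xi(\bu)=\pm1$. So $v$ fixes a nonzero vector of $\Delta_P$. The points of $\hat\TT^v$ at which the factor contributes then form finitely many cosets of a torus of positive dimension. The contribution is constant on them, as one sees from \eqref{mellin} and the fiber at $1\in\TT_P$. So its integral is zero.

If $P$ is empty, the factor contributes at one point, with the shift $z^{4kN}$. No coordinate of $\bu$ is $-1$, so $\bu$ lies in the identity component of $\TT^v$. Hence $v$ acts in the same way on the fibers of $\cL$ at $1$ and at $\bu$. Since $\bu$ lies on no proper $\TT_P$, the integral equals $z^{4kN}$ times the trace of $v$ on the costalk of $\cK$ at $\bu$. This costalk is $H^*(\fX_\bu,\omega)$.

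Next use Proposition~\ref{propfac}. The integral is the value at $v$ of the integral of $[\Ind^\WW M_s]$ over $\hat T_\sigma/W_N$. This space is the $N$th symmetric power of the quotient of $\mathbb C^*$ by inversion. Removing $\pm1$ from that quotient leaves a curve of Euler characteristic $-1$. Macdonald's formula for symmetric powers gives the factor $\Omega_*^{-1}$ for this curve. The two removed points give $\Omega_\nu$ and $\Omega_0$. Comparing the two computations, we obtain
\begin{equation}\label{fiber}
[\det\otimes H^*(\fX_\bu,\omega)]=z^{d_0}\,\bigl(\Omega_\nu\Omega_0/\Omega_*\bigr)^{(N)}\quad\text{as characters of }\WW_\bu .
\end{equation}

Let $H_j$ be the centralizer of an element of $C_j$. It is connected up to the central element $-1$, and the $j$th factor of $\WW_\bu$ is its Weyl group. Over $\bu$, the $j$th flag gives the Springer resolution for $H_j$. The $\det$-component of its direct image is $z^{2n_j}\omega_{C_j/G}$, where $n_j$ is the number of positive roots of $H_j$. We have $d=d_0-2\sum n_j$. Taking invariants in \eqref{fiber}, we find that the quotient stack in \eqref{variety} has Borel--Moore homology of character $z^d\,\mathbb H(z,w)$.

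All stabilizers in this stack are finite. Otherwise some closed orbit would have a cocharacter in its stabilizer, which $(*)$ forbids. So this homology is dual to $H_c^*(\mathcal M)$. A class of degree $i$ and weight $2j$ in $H_c^*(\mathcal M)$ contributes $(zw)^iw^{-2j}$. The substitution $t=zw$, $q=w^{-2}$ gives the formula.

Finally, the proof of Lemma~\ref{walls} is valid for mixed Hodge modules over $\mathbb C$. It shows that $H^*(\fX_\bu,\omega)$ is of Hodge--Tate type, and hence so is its summand.
\end{proof}

\section{Properties of the polynomials $\mathbb H$}\label{SecCor}

\subsection{Exchanging $z$ and $w$}
Conjugating $\lambda$ tensors $E_\lambda$ with $\det$. So \eqref{tri} shows that exchanging $z$ and $w$ sends $\tilde H^B_\lambda$ to $\tilde H^B_{\lambda'}$. The same holds for $\tilde H_\lambda$ and for the factors $D$ and $F$. The series $\Omega_\nu$ and $\Omega_*$ are therefore symmetric in $z$ and $w$.

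\begin{corollary}
The polynomial $H_c(q,t)$ of Theorem~\ref{main} satisfies the curious Poincar\'e duality
\[
H_c\bigl(1/(qt^2),\,t\bigr)=(qt)^{-d}H_c(q,t).
\]
\end{corollary}

\subsection{Positivity}
The following is a counterpart of the positivity of the multi-Kostka coefficients of \cite{GL}.

\begin{corollary}
For all irreducible characters $E_2,\dots,E_{2k}$ of $W_N$,
\[
\Bigl\langle\frac{\Omega_\nu\Omega_0}{\Omega_*},\ K[W_N]\otimes E_2\otimes\dots\otimes E_{2k}\Bigr\rangle\in\mathbb N[z,w].
\]
Likewise $\mathbb H(z,w)\in\mathbb N[z,w]$ in Theorem~\ref{main}.
\end{corollary}

\begin{proof}
Apply \eqref{fiber} with $\bu=(u_1,1,\dots,1)$ and $u_1$ general, so that $\WW_\bu=1\times W_N^{2k-1}$. The stack $\fX_\bu$ has finite stabilizers. So the scalar product is a Laurent polynomial with nonnegative integer coefficients. The weights on $H^i_c$ are at most $i$, so $w$ has no negative exponent. By symmetry, neither has $z$. The same argument applies to $\mathbb H$.
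\end{proof}

\subsection{Specializations}
At $q=1$, Theorem~\ref{main} gives the Betti numbers:
\[
\sum_i\dim H^i_c(\mathcal M)\,t^i=t^d\,\mathbb H(t,1).
\]
At $t=-1$ it gives the $E$-polynomial computed in \cite{Shu2}.

As an example, take $n=2$, $g=0$, $k=2$ and regular classes. We have $\tilde H^B_{(2)}=1+z^2\det$ and $\tilde H^B_{(1,1)}=1+w^2\det$. Hence
\begin{align*}
\frac{\mathbb H(z,w)}{(z+w)^2}&=\frac{2(1+z^2)^4}{(z^4-1)(z^2-w^2)}+\frac{2(1+w^2)^4}{(z^2-w^2)(1-w^4)}-\frac{16}{(z^2-1)(1-w^2)}\\
&=2(z^2+4+w^2).
\end{align*}
Thus $\mathcal M$ has the mixed Hodge polynomial of two copies of the product of $(\mathbb C^*)^2$ with a Fricke cubic surface.

\end{document}
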